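\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{note}[theorem]{Note}

\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\Spec}{Spec}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\BB}{\mathbb B}
\newcommand{\TT}{\mathbb T}
\newcommand{\cc}{\mathcal}
\newcommand{\Pb}{\overline{\mathcal P}}
\newcommand{\Aff}{AffSm/k}
\newcommand{\id}{\mathrm{id}}
\newcommand{\sw}{\mathrm{sw}}
\newcommand{\sgn}{\langle-1\rangle}
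\newcommand{\QQ}{\Omega^\infty_{\PP^1}\Sigma^\infty_{\PP^1}}

\begin{document}
\sloppy

\title[A schemewise motivic Segal theorem]{A schemewise motivic Segal theorem for open pairs of smooth schemes over an arbitrary field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The framed correspondences of V.~Voevodsky give a geometric model for motivic infinite loop spaces. Over an infinite perfect field, the canonical morphism $C_*Fr(-,(X,V))\to\QQ(X/V)$ is a group completion after sheafification. This is due to G.~Garkusha and I.~Panin for smooth schemes, and to A.~Druzhinin and A.~Tsybyshev for open pairs $(X,V)$.

We show that on affine schemes no sheafification is needed. For every field $k$, every smooth open pair $(X,V)$ and every smooth affine $k$-scheme $U$, the map of simplicial sets $C_*Fr(U,(X,V))\to\QQ(X/V)(U)$ is a group completion. If $V$ is dense in $X$, it is a weak equivalence, so that the morphisms $U_+\to X/V$ in $SH(k)$ are exactly the naive homotopy classes of framed correspondences. The proof does not use strict homotopy invariance. The statement fails for projective $U$ and for simplicial pairs.
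\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In~\cite{VoNotes} Voevodsky attached to smooth schemes $U,X$ over a field $k$ the set $Fr(U,X)$ of stable framed correspondences, with the aim of computing morphisms in $SH(k)$ geometrically. Garkusha and Panin~\cite{GP}, relying on~\cite{GPHoInv,AGP,GNP}, showed that over an infinite perfect field
\[C_*Fr(-,X)\to\QQ(X_+)\]
is a group completion locally in the Nisnevich topology. Characteristic $2$ was settled in~\cite{DP} and finite fields in~\cite{DK,EHKSY}. By~\cite{EHKSY}, the Zariski topology suffices. Over imperfect fields, the strict homotopy invariance theorem on which these results rest is treated in preprints of Druzhinin~\cite{DrSHI} and, with the characteristic inverted, of Garkusha~\cite{Ga}.

Open pairs $(X,X-S)$ were studied by Druzhinin~\cite{DrPairs} for affine $X$ and by Tsybyshev~\cite{Ts} in general. The main theorem of~\cite{Ts} says that
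\[C_*Fr(-,(X,X-S))\to\QQ(X/(X-S))\]
is a Nisnevich local equivalence if $k$ is infinite and perfect and $S$ contains no component of $X$.

All these theorems are local. For a general $U$ they express morphisms out of $U_+$ as hypercohomology, and do not say whether a given morphism comes from a correspondence defined on the whole of $U$. We prove that the theorems hold, with no fibrant replacement, on every smooth affine scheme over every field. The local theorems are not used in the proof, and for smooth schemes and open pairs they follow from it.

\section{The main theorem and its reduction to auxiliary statements}

The field $k$ is arbitrary. Smooth schemes are separated and of finite type over $k$, and $\Aff$ is the category of smooth affine schemes. Limits, colimits, fibres and cofibres of spaces and spectra are meant in the homotopical sense. For presheaves they are formed schemewise.

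\begin{notation}
A \emph{pair} is an object $\BB=(X,X-S)$ with $X$ smooth and $S\subset X$ a reduced closed subscheme. The letter $B$ stands for the pointed Nisnevich sheaf $X/(X-S)$. A smooth scheme $X$ is identified with $(X,\emptyset)$. We put $\TT=(\A^1,\Gm)$ and
\[(X,X-S)\wedge(X',X'-S')=(X\times X',\,X\times X'-S\times S').\]
As in~\cite{Ts}, $\BB$ is called \emph{connected} if $S$ contains no component of $X$. Thus $\BB\wedge\TT$ is always connected. For a finite pointed set $\Lambda$, the pair $\BB\otimes\Lambda$ is the disjoint union of copies of $\BB$ indexed by $\Lambda-\{*\}$.
\end{notation}

\begin{definition}
A \emph{datum} of level $m$ from $Y$ to $X$ is $c=(W,\psi)$, where $W$ is a smooth scheme with an \'etale morphism to $Y\times\A^m$, and $\psi=(\phi,g)\colon W\to\A^m\times X$ is a morphism. Its \emph{$S$-support} is the scheme $Z=\psi^{-1}(0\times S)$. If $Z$ is finite over $Y$, we call $c$ an \emph{immersed correspondence} from $Y$ to $\BB$. If in addition $Z\to Y\times\A^m$ is a closed immersion, $c$ is an \emph{explicit framed correspondence}.

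The set $Fr_m(Y,\BB)$ of~\cite{VoNotes,GP} consists of the \'etale germs of explicit framed correspondences along their supports. For affine $Y$, such a germ is a morphism $\psi$ defined on the henselisation of $Y\times\A^m$ along $Z$, and it has a representative with $W$ affine. The base point is the empty correspondence $\emptyset$. Put $\sigma c=(W\times\A^1,(\phi,t,g))$, with the coordinate $t$ of $\A^1$ placed last, and let $Fr=\bigcup_mFr_m$ be the union along the injections $\sigma$.

For $c,c'\in Fr_m(Y,\BB)$, let $c\oplus_mc'\in Fr_{m+1}(Y,\BB)$ be the disjoint union of $\sigma c$ and the translate of $\sigma c'$ to $t=1$.
\end{definition}

Write $C_*F(U)=F(U\times\Delta^\bullet)$. The presheaf $C_*F$ is $\A^1$-invariant, and $C_*$ turns naive homotopies $F\to F'(-\times\A^1)$ into simplicial ones.

\begin{definition}[\cite{GP}]
The \emph{framed motive} $M_{fr}(\BB)$ is the presheaf of connective spectra associated with the $\Gamma$-space $\Lambda\mapsto C_*Fr(-,\BB\otimes\Lambda)$. Let $\Omega_TE(U)$ be the fibre of $E(U\times\A^1)\to E(U\times\Gm)$. The external product $c\mapsto c\times\id_{\A^1}$ gives morphisms
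\[Fr(-,\BB)\wedge T\to Fr(-,\BB\wedge\TT),\qquad M_{fr}(\BB)\to\Omega_TM_{fr}(\BB\wedge\TT).\]
Together with the motivic equivalence $(\PP^1,\infty)\to T$, the first of these makes the spaces $C_*Fr(-,\BB\wedge\TT^n)$ into a $(\PP^1,\infty)$-spectrum $M_{\PP^1}(\BB)$. Since $Fr_0(-,\BB)=B$, there is a morphism $\varkappa\colon\Sigma^\infty_{\PP^1}B\to M_{\PP^1}(\BB)$.
\end{definition}

The morphism $\varkappa$ is a stable motivic equivalence (Proposition~\ref{p:kappa}). This defines the \emph{canonical morphism} $C_*Fr(-,\BB)\to\QQ(B)$, natural in $\BB$. The subscript $f$ denotes a fibrant replacement for the \emph{Zariski} topology on $Sm/k$.

\begin{theorem}\label{t:main}
Let $k$ be a field and $\BB=(X,X-S)$ a pair over $k$.
\begin{enumerate}
\item For every smooth affine $k$-scheme $U$, the canonical map
\[C_*Fr(U,\BB)\to\QQ(X/(X-S))(U)\]
is a group completion.
\item If $S$ contains no component of $X$, this map is a weak equivalence.
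\item If $S$ contains no component of $X$, then $M_{\PP^1}(\BB)_f$ is a motivic $\Omega$-spectrum. That is, its spaces are $\A^1$-invariant and satisfy Nisnevich descent, and the adjoint structure morphisms are schemewise equivalences. Moreover, $M_{\PP^1}(\BB)\to M_{\PP^1}(\BB)_f$ is a levelwise weak equivalence on every smooth affine scheme.
\end{enumerate}
\end{theorem}

Part (3) contains the main theorem of~\cite{Ts}. Taking homotopy groups in (1) and (2) gives the following.

\begin{corollary}
For $U\in\Aff$ and $i\geq0$ one has
\[\pi_iM_{fr}(\BB)(U)\cong\operatorname{Hom}_{SH(k)}(S^i\wedge\Sigma^\infty_{\PP^1}U_+,\Sigma^\infty_{\PP^1}B).\]
If $\BB$ is connected and $i=0$, this group is the coequaliser of the two maps of sets $Fr(U\times\A^1,\BB)\rightrightarrows Fr(U,\BB)$.
\end{corollary}

The next proposition, proved in Appendix~\ref{s:app}, marks the limits of the theorem.

\begin{proposition}\label{p:sharp}
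Over every field, the conclusions of Theorem~\ref{t:main}(1),(2) fail
\begin{enumerate}
\item for $U=\PP^1\times\PP^1$ and some connected pair;
\item for some smooth affine $U$, if $\BB$ is replaced by the simplicial cone $\A^1//\Gm$.
\end{enumerate}
\end{proposition}

We sort the ingredients of the proof into four groups: results that we quote; statements whose proofs adapt known arguments; a connectedness statement; and the schemewise cone and excision theorems. The new content lies mainly in the last group.

\subsection{Group 1}

\begin{lemma}\label{l:lift}
Let $H$ be an affine $k$-scheme which is henselian along a closed subset $C$, and let $H_0\subset H$ be a closed subscheme containing $C$ as a set. Then every $k$-morphism from $H_0$ to a smooth scheme extends to $H$.
\end{lemma}

Indeed, $(H,H_0)$ is a henselian pair, so for an affine target this follows from~\cite[Tag 07M7]{St}. A general target carries a torsor under a vector bundle with affine total space~\cite[Proposition 4.4]{We}, and one first lifts to it. We will also use that morphisms from two closed subschemes glue to a morphism from their union if they agree on the intersection.

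\begin{theorem}[\cite{Se,BF}]\label{t:segal}
Let $A$ be a special $\Gamma$-space with associated spectrum $E$. Then $A(S^1)\simeq\Omega^\infty\Sigma E$, and $A(S^0)\to\Omega^\infty E$ is a group completion. The latter map is a weak equivalence if $\pi_0A(S^0)$ is a group.
\end{theorem}

\begin{theorem}[{\cite[Theorem 3.3.4 and \S5.1]{AHW}}]\label{t:ahw}
Let $F$ be an $\A^1$-invariant simplicial presheaf on $Sm/k$. Suppose that $F(\emptyset)\simeq*$ and that $F$ takes Nisnevich squares of smooth affine schemes to cartesian squares. Then $F_f$ is $\A^1$-invariant and satisfies Nisnevich descent, and $F(U)\to F_f(U)$ is a weak equivalence for $U\in\Aff$.
\end{theorem}

\subsection{Group 2}

The next two statements are proved in Appendix~\ref{s:app}, since the cited sources restrict the field.

\begin{lemma}[cf.~\cite{GP,GNP}]\label{l:add}
Let $Y$ be smooth and $\BB$ a pair.
\begin{enumerate}
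\item The $\Gamma$-space $\Lambda\mapsto C_*Fr(Y,\BB\otimes\Lambda)$ is special, and $\oplus_m$ induces the addition on $\pi_0$.
\item The spectrum of the $\Gamma$-set $\Lambda\mapsto Fr(Y,\BB\otimes\Lambda)$ is the wedge of sphere spectra indexed by the correspondences with nonempty connected support.
\end{enumerate}
\end{lemma}

\begin{proposition}[{cf.~\cite[Theorem 4.1]{GP}}]\label{p:kappa}
For every pair, $\varkappa$ is a stable motivic equivalence.
\end{proposition}

\begin{theorem}[Cancellation; cf.~\cite{VoCanc,AGP}]\label{t:canc}
For every pair $\BB$ and $U\in\Aff$, the fibre of
\[M_{fr}(\BB)(U)\to\Omega_TM_{fr}(\BB\wedge\TT)(U)\]
has homotopy only in degree $-2$.
\end{theorem}

\subsection{Group 3}

\begin{proposition}\label{p:conn}
Let $\BB$ be a pair and $U\in\Aff$.
\begin{enumerate}
\item For every $x\in\pi_0C_*Fr(U,\BB)$ there is $x'$ such that $x+x'$ comes from $Fr(\Spec k,\BB)$.
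\item If $\BB$ is connected, then $C_*Fr(\Spec k,\BB)$ is connected. Hence $\pi_0C_*Fr(U,\BB)$ is a group.
\end{enumerate}
\end{proposition}

\subsection{Group 4}

The first theorem below is a schemewise form of the cone theorems of~\cite{GNP,DrPairs,Ts}.

\begin{theorem}[Cone theorem]\label{t:cone}
Let $S\subset S'$ be closed subsets of a smooth scheme $X$, and let $U\in\Aff$. Then the cofibre of
\[\operatorname{Cone}\bigl[M_{fr}(X-S,X-S')\to M_{fr}(X,X-S')\bigr](U)\to M_{fr}(X,X-S)(U)\]
has homotopy only in degree $0$.
\end{theorem}

For a pair $\BB$ and an open $V\subset X$, the theorem applies in particular to
\[M_{fr}(\BB\wedge V)\to M_{fr}(\BB\wedge X)\to M_{fr}(\BB\wedge(X,V)).\]

\begin{theorem}[Excision]\label{t:exc}
For every pair $\BB$, the presheaf of spaces $\Omega^\infty M_{fr}(\BB)$ takes Nisnevich squares of smooth affine schemes to cartesian squares.
\end{theorem}

\subsection{Deduction of the main theorem}

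\begin{proof}[Proof of Theorem~\ref{t:main}, granting the statements above]
Put $E_n=\Omega^\infty M_{fr}(\BB\wedge\TT^n)$. By Theorems~\ref{t:exc} and~\ref{t:ahw}, $E_{n,f}$ is $\A^1$-invariant, satisfies Nisnevich descent, and agrees with $E_n$ on $\Aff$. By Theorem~\ref{t:canc}, the morphism
\[E_{n,f}\to\Omega_TE_{n+1,f}\simeq\Omega_{\PP^1}E_{n+1,f}\]
is an equivalence on affine schemes. By Zariski descent it is an equivalence on all smooth schemes. So $(E_{n,f})_n$ is a motivic $\Omega$-spectrum.

By Lemma~\ref{l:add} and Theorem~\ref{t:segal}, $C_*Fr(U,\BB\wedge\TT^n)\to E_n(U)$ is a group completion. By Proposition~\ref{p:conn}, it is an equivalence if $U$ is affine and $\BB\wedge\TT^n$ is connected, in particular for all $n\geq1$. Hence $M_{\PP^1}(\BB)\to(E_{n,f})_n$ is a stable motivic equivalence. Proposition~\ref{p:kappa} now identifies $E_{0,f}$ with $\QQ(B)$, and all three assertions follow.
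\end{proof}

In Sections~\ref{s:red}--\ref{s:ext}, presheaves are defined on $\Aff$, and $U,Y$ are smooth and affine.

\section{Reducing Theorems~\ref{t:canc} and~\ref{t:exc} to the cone theorem}\label{s:red}

In this section we assume Theorem~\ref{t:cone}.

\subsection{Cancellation}
We follow Voevodsky's argument~\cite{VoCanc}, whose framed version is due to Ananyevskiy, Garkusha and Panin~\cite{AGP}. The cone theorem replaces their explicit homotopy for the swap of $\Gm^2$. Fix $i\geq0$ and write $\Pi(Y,\BB)=\pi_iM_{fr}(\BB)(Y)$.

\begin{note}\label{n:action}
The group $GL_m(k)\times GL_m(k)$ acts on $Fr_m$ through the coordinates and the framing $\phi$. Elements of $SL_m(k)\times SL_m(k)$ are products of elementary matrices, so their action is naively homotopic to the identity. Let $\sgn$ be the involution of $M_{fr}(\BB)$ which changes the sign of $\phi_1$.

Composition with $a\in Fr_s(Y',Y)$, the coordinates and framing of $a$ being written first, gives a map $a^*\colon\Pi(Y,\BB)\to\Pi(Y',\BB)$. It depends only on the homotopy class of $a$. It is additive under disjoint union of supports, by Lemma~\ref{l:add}(1). Also $(\sigma a)^*=a^*$, because for $c$ of even level $c\circ\sigma a$ and $\sigma(c\circ a)$ differ by an even permutation of the coordinates and of the framing. Thus $a^*$ is defined for every $a\in\pi_0M_{fr}(Y)(Y')$, and $(\sgn a)^*=\sgn a^*$.
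\end{note}

Let $e\colon\Gm\to\Gm$ be the constant map with value $1$. Call a class \emph{reduced} in the source, respectively in the target, if it is killed by $e^*$, respectively $e_*$, for each displayed factor $\Gm$. Let $\sw$ be the swap of two factors.

\begin{lemma}\label{l:swap}
If $\xi\in\Pi(Y,\BB\wedge\Gm^2)$ is reduced in the target, then $\sw_*\xi=-\sgn\xi$. If $\xi\in\Pi(U\times\Gm^2,\BB)$ is reduced in the source, then $\sw^*\xi=-\sgn\xi$.
\end{lemma}

\begin{proof}
Consider the square formed by $M_{fr}(\BB\wedge A_1\wedge A_2)(Y)$ with $A_1,A_2\in\{\Gm,\A^1\}$. A factor $\A^1$ does not change the framed motive. So the total fibre $R$ is the reduced summand of $M_{fr}(\BB\wedge\Gm^2)(Y)$. The total cofibre is $S^1\wedge S^1\wedge R$, where the symmetry of the square swaps the circles and acts on $R$ by $\sw_*$.

Apply Theorem~\ref{t:cone} to the two rows and then to the resulting column. It shows that the cofibre of $S^2\wedge R\to M_{fr}(\BB\wedge\TT^2)(Y)$ has no homotopy above degree $1$. This map is therefore injective on $\pi_{i+2}$. On its target the swap acts as $\sgn$, because $SL_3$ acts on the triple formed by $\phi_1$ and the two coordinates of $\TT^2$. The first claim follows.

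For the second claim, put $Y=U\times\Gm^2$ and let $e_1,e_2$ be $e$ on the two factors. The class $p=(1-e_1)(1-e_2)\in\pi_0M_{fr}(Y)(Y)$ is reduced in the target, so $\sw\circ p=-\sgn p$. Apply both sides to $\xi$, using Note~\ref{n:action}.
\end{proof}

\begin{lemma}\label{l:Gm}
The map $\Psi(\xi)=\xi\times\id_{\Gm}-\xi\times e$ is a bijection from $\Pi(U,\BB)$ onto the subgroup of $\Pi(U\times\Gm,\BB\wedge\Gm)$ of classes reduced in both source and target.
\end{lemma}

\begin{proof}
Let $x$ and $y$ be the coordinates on $\Gm$ in the source and in the target. Let $Fr^{[n]}(Y)$ consist of those $c\in Fr(Y\times\Gm,\BB\wedge\Gm)$ whose support $Z$ meets $\{y=x^l\}$ in a scheme finite over $Y$ for all $l\geq n$. This is an increasing filtration by subpresheaves, compatible with the $\Gamma$-structure.

The filtration is exhaustive. Indeed, $y$ and $y^{-1}$ satisfy monic equations over $k[Y][x^{\pm1}]$ on $Z$. For large $l$, the substitution $y=x^l$ turns them into equations of integral dependence of $x$ and $x^{-1}$ over $k[Y]$.

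Define $\rho_n\colon Fr^{[n]}\to Fr(-,\BB)$ by taking $x$ as a new first coordinate and $y-x^n$ as a new first framing function. For $n\geq2$ and $c\in Fr(Y,\BB)$, both $c\times\id$ and $c\times e$ lie in $Fr^{[n]}$. Their images are $c\circ a$ and $c\circ b$, where $a,b\in Fr_1(Y,Y)$ are given by the functions $x-x^n$ and $1-x^n$ on $\Gm$.

The family $\lambda x+1-\lambda-x^n$ on $\A^1$ joins $b$ to the disjoint union of $a$ and the germ of $x-x^n$ at $0$. The germs of $x-\lambda x^n$ join the latter to $\sigma(\id)$. Hence $\rho_n\Psi=-1$ on homotopy groups. If $\Psi\xi=0$, then $\Psi\xi$ vanishes at some stage $n$ of the filtration, and so $\xi=0$.

Now let $\zeta\in\Pi(U\times\Gm,\BB\wedge\Gm)$ be reduced in source and target, and lift it to a stage of the filtration. Let $\Psi\zeta$ and $\Psi'\zeta$ be obtained by adding the new factors $\Gm$ in the second and in the first place, respectively. By Lemma~\ref{l:swap},
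\[\Psi'\zeta=\sw^*\sw_*\Psi\zeta=\Psi\zeta.\]
This equality holds at some stage $n$ of the filtration defined by the first factors. Applying $\rho_n$ to those factors gives $-\zeta=\Psi(\rho_n\zeta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:canc}]
Let $C$ be the cone of $M_{fr}(\BB\wedge\Gm)\to M_{fr}(\BB\wedge\A^1)$. It is the suspension of the summand of $M_{fr}(\BB\wedge\Gm)$ reduced in the target. For an $\A^1$-invariant $E$, the spectrum $\Omega_TE(U)$ is the desuspension of the summand of $E(U\times\Gm)$ reduced in the source. Under these identifications $M_{fr}(\BB)\to\Omega_TC$ induces $\pm\Psi$, so it is an equivalence.

By Theorem~\ref{t:cone}, the cofibre $D$ of $C\to M_{fr}(\BB\wedge\TT)$ is concentrated in degree $0$. It is $\A^1$-invariant, so $\Omega_TD$ is concentrated in degree $-1$. The fibre in the theorem is $\Sigma^{-1}\Omega_TD(U)$.
\end{proof}

\subsection{Excision}
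The cone theorem describes the effect of a Nisnevich square in the target. We deduce from it that one $T$-suspension kills every obstruction to excision in the source.

\begin{proof}[Proof of Theorem~\ref{t:exc}]
Take a Nisnevich square in $\Aff$ with $V\subset U$ open, $U'\to U$ \'etale and $V'=V\times_UU'$. Add base points and let $\cc K$ be the total cofibre in pointed presheaves of spaces. For a presheaf of spectra $E$, the mapping spectrum $E(\cc K)$ is the fibre of
\[E(U)\to E(V)\times_{E(V')}E(U').\]
So it suffices to prove that $\pi_iM_{fr}(\BB)(\cc K)=0$ for $i\geq-1$. By Theorem~\ref{t:canc}, the map
\begin{equation}\label{e:susp}
\pi_iM_{fr}(\BB)(\cc K)\to\pi_i\bigl(\Omega_TM_{fr}(\BB\wedge\TT)\bigr)(\cc K)
\end{equation}
is injective for $i\geq-1$. We show that it is zero.

Let $\Phi$ be the colimit-preserving functor from pointed presheaves of spaces to presheaves of spectra with $\Phi(Y_+)=M_{fr}(Y\wedge\TT)$. Its values are $\A^1$-invariant. It inverts the projections $Y\times\A^1\to Y$, hence all morphisms $\cc X\to C_*\cc X$. Let $T'$ be the presheaf quotient $\A^1/\Gm$. Correspondences of level zero give maps $Y_+\wedge T'\to Fr(-,Y\wedge\TT)$, which extend by colimits to a natural transformation
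\[\alpha_{\cc X}\colon\Sigma^\infty(\cc X\wedge T')\to\Phi(\cc X).\]

We claim that $\alpha_{\cc K}=0$. Morphisms from a henselian pair lift uniquely along an \'etale morphism once a lift on the closed subscheme is given. Therefore
\[Fr(-,(U',V')\wedge\TT)=Fr(-,(U,V)\wedge\TT).\]
Let $D'$ and $D$ be the cofibres in Theorem~\ref{t:cone} for these two pairs. Then $\Phi(\cc K)$ is the fibre of $D'\to D$, so it has no homotopy above degree $0$. On the other hand, $T'$ is $\A^1$-equivalent to the suspension of $\Gm$. So $C_*\Sigma^\infty(\cc K\wedge T')$ has no homotopy below degree $1$. Since $\alpha_{\cc K}$ factors through this presheaf, it is zero.

By Theorem~\ref{t:segal}, an element of the source of~\eqref{e:susp} is a morphism
\[\xi\colon S^{i+1}\wedge\cc K\to C_*Fr(-,\BB\otimes S^1).\]
As $\cc K$ is a finite colimit of representables, $\xi$ factors through $C_*\cc X$, where $\cc X=Fr_m(-,\BB\otimes S^1)$ for some $m$.

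Composition with $c\in Fr_m(Y,\BB\otimes\Lambda)$, the coordinates and framing of $c$ now being written first, is a morphism
\[M_{fr}(Y\wedge\TT)\to M_{fr}((\BB\otimes\Lambda)\wedge\TT).\]
It is natural in $(Y,c)$ and in $\Lambda$, and it is trivial for $c=\emptyset$. These morphisms assemble to
\[\mu\colon\Phi(C_*\cc X)\simeq\Phi(\cc X)\to M_{fr}((\BB\otimes S^1)\wedge\TT).\]
By Theorem~\ref{t:segal}, the infinite loop space of the target is the connected space $C_*Fr(-,(\BB\otimes S^1)\wedge\TT)$. By construction $\mu\alpha_{\cc X}$ is adjoint to the external product. The same holds for $\mu\alpha_{C_*\cc X}$, since the target is $\A^1$-invariant. Hence the image of $\xi$ under~\eqref{e:susp} is adjoint to
\[\mu\circ\alpha_{C_*\cc X}\circ\Sigma^\infty(\xi\wedge T')=\mu\circ\Phi(\xi)\circ\Sigma^{i+1}\alpha_{\cc K}=0.\qedhere\]
\end{proof}

\section{The schemewise cone theorem}\label{s:cone}

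We turn to Theorem~\ref{t:cone}. By Lemma~\ref{l:add}(2), the cofibre in question is a direct sum over the components of $X$, and a component contained in $S$ contributes zero. So we assume that $(X,X-S)$ is connected. Put
\[\cc A=Fr(-,(X-S,X-S')),\quad\cc P=Fr(-,(X,X-S')),\quad\cc G=Fr(-,(X,X-S)).\]

\begin{definition}
The \emph{essential part} of $p\in\cc P(Y)$ is its germ along those connected components of its $S'$-support which meet its $S$-support. Let $\Pb(Y)$ be the quotient of $\cc P(Y)$ in which correspondences with the same essential part are identified.
\end{definition}

A pullback of an inessential component has no essential components. Hence $\Pb$ is a presheaf, and $\cc P\to\cc G$ factors through $\Pb$. The operations $\oplus_m$ descend to $\Pb$.

\begin{proposition}\label{p:fibre}
The homotopy fibre of $C_*\Pb(U)\to C_*\cc G(U)$ over $\emptyset$ is contractible.
\end{proposition}

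\begin{proof}[Proof of Theorem~\ref{t:cone}, granting Proposition~\ref{p:fibre}]
Replacing $X$ by $X\otimes\Lambda$ makes $\cc A,\cc P,\Pb,\cc G$ into presheaves of $\Gamma$-sets. The proof of Lemma~\ref{l:add} applies to $\Pb$ unchanged, the wedge in (2) being indexed by the essential connected correspondences. The inessential connected correspondences are exactly those of $\cc A$. So $\cc A(Y)\to\cc P(Y)\to\Pb(Y)$ gives a cofibre sequence of spectra for each $Y$. Thus the cone in the theorem is the spectrum of the special $\Gamma$-space $C_*\Pb(U)$.

By Propositions~\ref{p:conn}(2) and~\ref{p:fibre}, $C_*\Pb(\Spec k)$ is connected. Proposition~\ref{p:conn}(1), applied to $\cc P$, then shows that $\pi_0C_*\Pb(U)$ is a group. So is $\pi_0C_*\cc G(U)$. By Theorem~\ref{t:segal} and Proposition~\ref{p:fibre}, the map of associated connective spectra is injective on $\pi_0$ and bijective on higher homotopy groups. This is the assertion.
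\end{proof}

\section{Jets and extendable correspondences}\label{s:jets}

We compare $\Pb$ and $\cc G$ through first order data along the support. Such data also appear in the normally framed correspondences of~\cite{EHKSY} and the first order correspondences of~\cite{DrGeom}. Everything concerning only $\cc G$ and $\cc J$ below is valid for an arbitrary pair $(X,X-S)$.

\begin{definition}
Let $c=(W,\psi)$ be an immersed correspondence from $Y$ to $(X,X-S)$, and let $I$ be the ideal of its $S$-support $Z$. The \emph{jet} (or \emph{$S$-jet}) $j(c)$ is the $(Y\times\A^m)$-scheme $Z^{(1)}=V(I^2)$ together with $\psi|_{Z^{(1)}}$. If $c$ is a framed correspondence, $Z^{(1)}$ is a closed subscheme of $Y\times\A^m$. Let $\cc J_m(Y)$ be the set of jets of elements of $\cc G_m(Y)$.

Pullback, $\sigma$ and $\oplus_m$ are well defined on jets. So there is a presheaf $\cc J=\bigcup_m\cc J_m$ with morphisms $\Pb\to\cc G\to\cc J$.
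\end{definition}

\begin{note}\label{n:nak}
We say that a datum $(W,\psi)$ \emph{contains} $a=(Z^{(1)},\psi_0)\in\cc J_m(Y)$ if a lift $Z^{(1)}\to W$ is given on which $\psi$ restricts to $\psi_0$. Let $I$ be the ideal of $Z$ in $W$, and $I'$ the ideal of the $S$-support of the datum. By \'etaleness $Z^{(1)}=V(I^2)$, so $I'+I^2=I$. By Nakayama's lemma, $Z$ is an open and closed subscheme of the $S$-support. The germ of the datum along $Z$ is then a framed correspondence with jet $a$.
\end{note}

\begin{definition}
A jet $a\in\cc J(Y)$ is \emph{extendable} if $a=\iota^*\tilde a$ for some $\iota\colon Y\to\A^n$ and $\tilde a\in\cc J(\A^n)$. By increasing $n$ we may take $\iota$ to be a closed immersion. Let $\cc J^e\subset\cc J$ be the subpresheaf of extendable jets, and let $\cc G^e$ and $\Pb^e$ be its preimages.
\end{definition}

For a morphism of presheaves of sets $f\colon\cc X\to\cc Y$ and $a\in\cc Y(Y)$, let $\cc X_a$ be the simplicial set whose $q$-simplices are the $x\in\cc X(Y\times\Delta^q)$ such that $f(x)$ is the pullback of $a$.

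\begin{lemma}\label{l:fibrewise}
If $\cc X_a$ is contractible for all $Y$ and $a$, then $C_*\cc X\to C_*\cc Y$ is a schemewise equivalence.
\end{lemma}

\begin{proof}
Put $\cc X^{(q)}(Y)=\coprod_{a\in\cc Y(Y)}(\cc X_a)_q$. By assumption $\cc X^{(\bullet)}\to\cc Y$ is a schemewise equivalence. Contracting $\Delta^q$ to a vertex shows that $\cc X=\cc X^{(0)}\to\cc X^{(q)}$ is a naive homotopy equivalence. So both $C_*\cc X\to C_*\cc X^{(\bullet)}$ and $C_*\cc X^{(\bullet)}\to C_*\cc Y$ are equivalences on diagonals.
\end{proof}

\begin{lemma}\label{l:G}
For every $a\in\cc J(Y)$, the simplicial set $\cc G_a$ is contractible.
\end{lemma}

\begin{proof}
Work at any level $m$ at which $a=(Z^{(1)},\psi_0)$ is defined. Let $H$ be the henselisation of $Y\times\Delta^q\times\A^m$ along $Z\times\Delta^q$. By Note~\ref{n:nak}, a $q$-simplex is an extension of $\psi_0$ from $Z^{(1)}\times\Delta^q$ to $H$. Since $H$ is flat over $\Delta^q$, compatible simplices on the faces glue to a morphism on $H|_{\partial\Delta^q}$. It glues with $\psi_0$, and the result extends to $H$ by Lemma~\ref{l:lift}.
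\end{proof}

The next two propositions are proved in Sections~\ref{s:mov} and~\ref{s:ext}.

\begin{proposition}\label{p:P}
For every extendable $a\in\cc J(Y)$, the simplicial set $\Pb_a$ is contractible.
\end{proposition}

\begin{proposition}\label{p:ext}
Let $L\subset C_*\cc G(U)$ be a finite connected simplicial subset containing $\emptyset$. There is $b\in\cc J^e(U)$ such that, for all large $m$, the jet $j(x)\oplus_mb$ is extendable for every simplex $x$ of $L$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{p:fibre}]
By Lemmas~\ref{l:fibrewise}, \ref{l:G} and Proposition~\ref{p:P}, both $C_*\Pb^e$ and $C_*\cc G^e$ are equivalent to $C_*\cc J^e$. So
\begin{equation}\label{e:e}
C_*\Pb^e(U)\to C_*\cc G^e(U)
\end{equation}
is a weak equivalence. Every jet over $\Delta^q\cong\A^q$ is extendable. Hence $C_*\Pb(\Spec k)\simeq C_*\cc G(\Spec k)$, and this space is connected by Proposition~\ref{p:conn}(2).

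Let $F$ be the homotopy fibre in question. A map from a sphere to $F$ factors through the homotopy fibre $F'$ of a map $L'\to L$ of finite simplicial subsets, with $L$ connected and containing $\emptyset$. It suffices to show that $F'\to F$ is null-homotopic.

Take $b=\iota^*\tilde b$ as in Proposition~\ref{p:ext}. By Proposition~\ref{p:P}, $\tilde b$ is the jet of some $\tilde p\in\Pb(\A^n)$. Then $p=\iota^*\tilde p$ is homotopic to $\tilde p(0)$, so it is joined to $\emptyset$ by an edge path. Choose $m$ so large that $L'$, $L$ and this path have level $m$, and that Proposition~\ref{p:ext} applies.

Since $x\oplus_m\emptyset=\sigma x$, the path gives compatible homotopies from the inclusions of $L'$ and $L$ to the maps $x\mapsto x\oplus_mp$. These maps factor through~\eqref{e:e}. Thus, up to homotopy and transport along the path, $F'\to F$ factors through a homotopy fibre of~\eqref{e:e}, which is contractible.
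\end{proof}

\section{A moving lemma over affine space}\label{s:mov}

Over $\A^n$ one can make the zero scheme of a framing finite by changing its projection to $\A^n$. The idea goes back to Suslin's equidimensionality theorem~\cite{Su}. The substitutions are those of Nagata's proof of Noether normalisation, which also underlie the moving lemmas of~\cite{GNP,Ts}.

\begin{note}\label{n:graph}
Let $c=(W,\psi)$ be a datum of level $m$ with $W$ affine, and let $\eta=(\eta_1,\dots,\eta_s)$ be functions on $W$. Let $c^\eta$ be the datum $(W\times\A^s,(\phi,v,g))$ of level $m+s$ whose new coordinates are $z=v+\eta$, where $v$ is the coordinate vector of $\A^s$. Thus $c^0=\sigma^sc$.

Suppose that a closed subscheme $\Theta\subset W$ maps to $Y\times\A^m$ by a closed immersion. Then $k[W]$ is generated over $k[Y\times\A^m]$ by functions $\eta_1,\dots,\eta_s$ vanishing on $\Theta$. For such $\eta$, the subscheme $W\times0$ of $c^\eta$ is closed in $Y\times\A^{m+s}$, and $c^\eta$ agrees with $\sigma^sc$ on $\Theta\times\A^s$.
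\end{note}

\begin{lemma}\label{l:noether}
Let $R$ be a $k$-algebra of dimension at most $n$, finite over a subalgebra $k[y_1,\dots,y_n,\eta_1,\dots,\eta_s]$. There are polynomials $q_1,\dots,q_n\in(z_1,\dots,z_s)^2\subset k[z]$ such that $R$ is finite over $k[y+q(\eta)]$.
\end{lemma}

\begin{proof}
Use induction on $s$. If $s>0$, the elements $y,\eta$ satisfy a nonzero polynomial relation. Take $d\geq2$ larger than its degree and put
\[y_i'=y_i-\eta_s^{d^i},\qquad\eta_l'=\eta_l-\eta_s^{d^{n+l}}\quad(l<s).\]
The relation becomes an equation for $\eta_s$ over $k[y',\eta']$ with leading coefficient in $k^*$. Apply the induction hypothesis to $y',\eta'$. The resulting elements $y'+q'(\eta')$ have the required form.
\end{proof}

\begin{lemma}\label{l:move}
Let $c=(W,\psi)$ be an explicit framed correspondence of level $m$ from $\A^n$ to $(X,X-S)$, with $W$ affine and with support $Z$. (For $S=\emptyset$ this is any datum with $W$ affine.) Let $\Theta\subset W$ be a closed subscheme which contains $Z^{(1)}$, is finite over $\A^n$, and maps to $\A^n\times\A^m$ by a closed immersion.

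After shrinking $W$ around $\Theta$, there is a datum $h$ of some level $m+s$ from $\A^n\times\A^1$ to $X$, with underlying affine scheme $W\times\A^s\times\A^1$, whose fibres $h_0,h_1$ over $0,1\in\A^1$ have the following properties.
\begin{enumerate}
\item $h_0=\sigma^sc$.
\item On $\Theta\times V((v)^2)\times\A^1$, the \'etale morphism of $h$ and its morphism to $\A^{m+s}\times X$ agree with those of the constant family $\sigma^sc$.
\item $h_1$ is an explicit framed correspondence from $\A^n$ to the scheme $X$. Its $S$-support is $Z\times0$, and its $S$-jet is $\sigma^sj(c)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I$ be the ideal of $\Theta$ and $(y,x)\colon W\to\A^n\times\A^m$ the \'etale morphism. Choose $\epsilon_1,\dots,\epsilon_m\in I$ successively so that $\phi_r+\epsilon_r$ vanishes at no generic point of
\[V(\phi_1+\epsilon_1,\dots,\phi_{r-1}+\epsilon_{r-1})-\Theta.\]
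This is possible by prime avoidance: take $\epsilon_r$ nonzero at exactly those generic points at which $\phi_r$ vanishes. Since $\dim\Theta\leq n$, the scheme $N=V(\phi+\epsilon)$ has dimension at most $n$.

The datum $(W,(\phi+\epsilon,g))$ contains $j(c)$, so its $S$-support has the form $Z\sqcup Z'$. Nothing has changed on $\Theta$, so $Z'$ misses $\Theta$. We remove $Z'$ by inverting a function equal to $1$ on $\Theta$ and to $0$ on $Z'$.

Choose $\eta_1,\dots,\eta_s\in I$ as in Note~\ref{n:graph}. Since $\Theta$ is finite over $\A^n$, we can include among them, for each $r$, a nonconstant monic polynomial in $x_r$ over $k[y]$. Then $k[W]$ is finite over $k[y,\eta]$. Lemma~\ref{l:noether} gives $q$ such that $y+q(\eta)\colon N\to\A^n$ is finite.

Let $\lambda$ be the coordinate on $\A^1$ and put $z=v+\lambda\eta$. Define $h$ by the morphisms
\begin{align*}
(y+\lambda q(z),\,\lambda,\,x,\,z)&\colon W\times\A^s\times\A^1\to\A^n\times\A^1\times\A^m\times\A^s,\\
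(\phi+\lambda\epsilon,\,v,\,g)&\colon W\times\A^s\times\A^1\to\A^m\times\A^s\times X.
\end{align*}
The first is \'etale, as it differs from $(y,\lambda,x,v)$ by automorphisms of the source and the target. Property (1) is clear. On $\Theta\times V((v)^2)\times\A^1$ we have $\epsilon=0$, $z=v$ and $q(z)=0$, which gives (2).

The zero scheme of the framing of $h_1$ is $N\times0$. It is finite over $\A^n$ and closed in $\A^n\times\A^{m+s}$. It meets $g^{-1}(S)$ in $Z\times0$, and the jet is given by (2). This proves (3).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:P}]
Let $Y\subset\A^n$ be closed and let $a$ be the restriction of $\tilde a=(\tilde Z^{(1)},\tilde\psi)\in\cc J(\A^n)$. Lemma~\ref{l:move} with $\Theta=\tilde Z^{(1)}$ shows that $\Pb_a$ is nonempty. Let $K$ be a finite ordered simplicial complex and $u\colon K\to\Pb_a$ a map, defined at level $m$. By simplicial approximation it suffices to show that $u$ is null-homotopic. We represent each $u(\mu)$, for $\mu$ a simplex of $K$, by its essential part in $\cc P(Y\times\Delta^\mu)$.

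\emph{Step 1. Representatives which grow on passing to faces.}
Let $K'$ be the second barycentric subdivision of $K$. Its vertices are chains of simplices of $K$, and its simplices are nested families of chains. Sending a chain to a vertex of its smallest member defines a simplicial approximation $\nu\colon K'\to K$ of the identity. Order the vertices of $K'$ so that $\nu$ is monotone.

For a simplex $\tau$ of $K'$, let $\mu(\tau)$ be the largest member of the smallest chain in $\tau$. Then $\nu(\tau)\subset\mu(\tau)$, and $\tau'\subset\tau$ implies $\mu(\tau')\supset\mu(\tau)$. Let $p_\tau\in\cc P(Y\times\Delta^\tau)$ be the pullback of $u(\mu(\tau))$ along $\nu$, with no components discarded, and let $Z_\tau$ be its $S'$-support. Then $p_\tau$ represents $u\nu(\tau)$, and
\begin{equation}\label{e:grow}
p_\tau|_{\tau'}\text{ is the germ of }p_{\tau'}\text{ along an open and closed part of }Z_{\tau'}\quad(\tau'\subset\tau).
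\end{equation}

\emph{Step 2. Gluing.}
Let $\Delta$ be the algebraic simplex on all vertices of $K'$. In $\A^n\times\Delta\times\A^m$ consider the closed subset
\[C=(\tilde Z\times\Delta)\cup\bigcup_\tau Z_\tau,\]
which is finite over $\A^n\times\Delta$. Let $H$ be the henselisation along $C$. Below, restriction to a subcomplex of $K'$ means restriction to the union of the corresponding schemes $Y\times\Delta^\tau$.

By~\eqref{e:grow}, $C|_\tau=\bigcup_{\tau'\subset\tau}Z_{\tau'}$, and $Z_\tau$ is open and closed in this set. Hence $H|_\tau=H_\tau\sqcup H'_\tau$. Here $H_\tau$ is the henselisation of $Y\times\Delta^\tau\times\A^m$ along $Z_\tau$, and $H'_\tau$ is henselian along a closed subset lying over $\partial\tau$.

We construct $\psi\colon H|_{K'}\to\A^m\times X$, equal to $p_\tau$ on every $H_\tau$, by induction on the dimension of $\tau$. Suppose that $\psi$ is given over $\partial\tau$. By~\eqref{e:grow}, it agrees with $p_\tau$ on $H_\tau|_{\tau'}$ for each proper face $\tau'$. By flatness, it then agrees with $p_\tau$ on $H_\tau|_{\partial\tau}$. Extend it over $H_\tau$ by $p_\tau$, and over $H'_\tau$ by Lemma~\ref{l:lift}.

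Every $p_\tau$ has $S$-jet $a$. So $\psi$ agrees with $\tilde\psi$ on the intersection of $H|_{K'}$ with $\tilde Z^{(1)}\times\Delta$. Glue the two morphisms, extend to $H$ by Lemma~\ref{l:lift}, and descend to an affine \'etale neighbourhood $W$ of $C$. We obtain a datum $c$ from $\A^n\times\Delta$ to $X$. It contains the pullback of $\tilde a$, and over $Y\times\Delta^\tau$ its germ along $Z_\tau$ is $p_\tau$.

The $S$-support of $c$ meets $C$ only in $\tilde Z\times\Delta$. By Note~\ref{n:nak} we may shrink $W$ around $C$ so that it equals $\tilde Z\times\Delta$.

\emph{Step 3. Moving.}
Apply Lemma~\ref{l:move} to $c$ over the affine space $\A^n\times\Delta$. For $\Theta$ take the union of $\tilde Z^{(1)}\times\Delta$ and the schemes $Z_\tau^{(1)}\subset Y\times\Delta^\tau\times\A^m$ underlying the $S'$-jets of the $p_\tau$.

By property (2), the restriction of $h$ to $Y\times\Delta^\tau\times\A^1$ contains the pullback of the $S'$-jet of $\sigma^sp_\tau$. By Note~\ref{n:nak}, its germ along $Z_\tau\times0\times\A^1$ is an element
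\[h^\tau\in\cc P(Y\times\Delta^\tau\times\A^1).\]
The $S'$-jet determines the $S$-jet, so $h^\tau$ has $S$-jet $a$. For $\tau'\subset\tau$, the elements $h^\tau|_{\tau'}$ and $h^{\tau'}$ are germs of one datum along nested open and closed parts of its $S'$-support, and they have the same $S$-support. So they are equal in $\Pb$.

The $h^\tau$ therefore define a homotopy from $u\nu$ to a map $u'\colon K'\to\Pb_a$. By property (3), $h_1|_{Y\times\Delta}$ is a simplex of $\Pb_a$, and each $u'(\tau)$ is its face corresponding to $\tau$. Thus $u'$ factors through a single simplex, and $u$ is null-homotopic.
\end{proof}

\section{Extension to affine space and connectedness}\label{s:ext}

In this section $(X,X-S)$ is an arbitrary pair.

\begin{definition}
A list $(a_1,\dots,a_r)$ of elements of $\cc J(Y)$ is \emph{extendable} if there are a closed immersion $Y\subset\A^n$ and an immersed correspondence $\tilde c=(W,\psi)$ from $\A^n$ to $(X,X-S)$, with $W$ affine, such that the jet of $\tilde c|_Y$ is isomorphic to the disjoint union of the $a_i$, taken at the level of $\tilde c$.
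\end{definition}

Extendable lists are stable under reordering, pullback and concatenation. For the last two, pass to a product of affine spaces.

\begin{lemma}\label{l:lists}
\begin{enumerate}
\item If the list $(a)$ is extendable, then so is the jet $a$.
\item If $(a_1,\dots,a_r)$ is extendable and all $a_i$ lie in $\cc J_m(Y)$, then $(a_1\oplus_ma_2,a_3,\dots,a_r)$ is extendable.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Apply Note~\ref{n:graph} to $\tilde c$, with $\Theta$ the scheme underlying $a$. Then $\tilde c^{\,\eta}$ is an explicit framed correspondence, and its restriction to $Y$ has jet $\sigma^sa$.

(2) We may assume that $\tilde c$ has level $l\geq m$. Choose one function $\eta$ on $W$ which is $1$ on the scheme underlying $a_2$ and $0$ on those underlying the other $a_i$. In $\tilde c^{\,\eta}$, interchange the coordinates with indices $m+1$ and $l+1$, and likewise the framing functions. The result extends the new list.
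\end{proof}

The next lemma extends a homotopy from $U$ to an affine space, at the cost of an error term which is constant along the homotopy. The use of an \'etale neighbourhood and the rescaling of the homotopy parameter recall the arguments of Lindel~\cite{Li} and Quillen~\cite{Qu} for projective modules.

\begin{lemma}\label{l:theta}
For each $m$ there is a map $\delta\colon\cc G_m(U)\to\cc J(U)$ with the following property. If $x\in\cc G_m(U\times\Delta^q)$ and $x_0$ is any vertex of $x$, then the list $(j(x),\delta(x_0))$ over $U\times\Delta^q$ is extendable.
\end{lemma}

\begin{proof}
Choose a closed immersion $U\subset\A^n$. Since $U$ is smooth, Lemma~\ref{l:lift} gives an affine \'etale neighbourhood of $U$ in $\A^n$ with a retraction onto $U$. This is a datum of level $0$ from $\A^n$ to $U$. Apply Lemma~\ref{l:move} to it, with the empty closed subset of the target and with $\Theta=U$.

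We get an explicit framed correspondence $\theta=(W_\theta,(\phi_\theta,r))$ of some level $s$ from $\A^n$ to $U$, whose restriction to $U$ contains the jet of $\sigma^s\id_U$. By Note~\ref{n:nak}, the scheme underlying the jet of $\theta|_U$ is a disjoint union $\Xi_1\sqcup\Xi_0$, where $\Xi_1$ carries the jet of $\sigma^s\id_U$. Choose $\beta\in k[W_\theta]$ with $\beta=1$ on $\Xi_1$ and $\beta=0$ on $\Xi_0$. These choices do not depend on $x$.

Identify $\Delta^q$ with $\A^q$ so that the given vertex is the origin. Represent $x$ by $(W,(\phi,g))$ with $W$ affine. Let $\tilde W$ be the pullback of $W$ along
\[W_\theta\times\A^q\to U\times\A^q,\qquad(w,t)\mapsto(r(w),\beta(w)t).\]
It is \'etale over $(\A^n\times\A^q)\times\A^m\times\A^s$. The datum $\tilde x=(\tilde W,(\phi,\phi_\theta,g))$ is a composite of framed correspondences. So it is an explicit framed correspondence from $\A^n\times\A^q$ to $(X,X-S)$.

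The ideal of its support contains $\phi_\theta$. Hence the jet of $\tilde x|_{U\times\A^q}$ lies over $(\Xi_1\sqcup\Xi_0)\times\A^q$. The part over $\Xi_1\times\A^q$ is $\sigma^sj(x)$. On $\Xi_0\times\A^q$ the displayed map is $(w,t)\mapsto(r(w),0)$. So the other part is pulled back from a jet over $U$ which depends only on $x_0$. Call this jet $\delta(x_0)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:ext}]
Take $\delta$ for a level at which $L$ is defined, and omit $j$ from the notation. Let $v_1,\dots,v_r$ be the vertices of $L$. By Lemma~\ref{l:theta}, the list
\[\ell=(v_1,\delta v_1,\dots,v_r,\delta v_r)\]
is extendable. If $w,w'$ are the ends of an edge, in either order, then $(w,\delta w')$ is extendable: apply the lemma to the edge and $w'$, and restrict to the other end.

Let $x$ be a simplex of $L$. Choose an edge path $w_1,\dots,w_l=\emptyset$ in $L$ without repeated vertices, starting at a vertex of $x$. Up to order, $(x,\ell)$ is the concatenation of the extendable lists
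\[(x,\delta w_1),\ (w_1,\delta w_2),\ \dots,\ (w_{l-1},\delta w_l),\ (\emptyset)\]
and of the lists $(v,\delta v)$ for the vertices $v$ off the path. So $(x,\ell)$ is extendable.

Let $b$ be an iterated $\oplus$-sum of the entries of $\ell$, formed at sufficiently high levels. By Lemma~\ref{l:lists}(2), the lists $(b)$, $(x,b)$ and $(x\oplus_mb)$ are extendable for all large $m$. Now apply Lemma~\ref{l:lists}(1).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:conn}]
(1) For $c\in\cc G(U)$, the jet $j(c)\oplus_m\delta(c)$ is extendable for large $m$, by Lemmas~\ref{l:theta} and~\ref{l:lists}. It is therefore homotopic to a jet defined over $k$. By Lemmas~\ref{l:fibrewise} and~\ref{l:G}, $\pi_0C_*\cc G(U)=\pi_0C_*\cc J(U)$, and the claim follows.

(2) As in~\cite[Section 7]{Ts}, we translate in \'etale coordinates. By Lemma~\ref{l:add}(1), it suffices to join to $\emptyset$ a correspondence $c=(W,\psi)\in\cc G_m(\Spec k)$ whose support is one point $z$. Shrinking $X$ and $W$, we may assume that there is an \'etale morphism $X\to\A^d$. Let $\pi\colon\A^m\times X\to\A^{m+d}$ be the induced morphism.

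Since $\dim S<d$, the image of
\[W\times S\to\A^{m+d},\qquad(w,s)\mapsto\pi(0,s)-\pi\psi(w),\]
lies in the zero set of a nonzero polynomial $F$. For large $N$, the curve $\gamma(t)=(t^N,t^{N^2},\dots,t^{N^{m+d}})$ satisfies $F\circ\gamma\neq0$. The scheme
\[W'=\{(w,t,p)\in W\times\A^1\times(\A^m\times X):\ \pi(p)=\pi\psi(w)+\gamma(t)\}\]
is \'etale over $W\times\A^1$. With the projection $p$ it is a datum from $\A^1$ to $X$, whose $S$-support lies over the finite set $F(\gamma(t))=0$.

Over $t=0$ the graph of $\psi$ is open in $W'$. So $(z,0,\psi(z))$ is an isolated point of the $S$-support. The germ at this point is a framed correspondence over $\A^1$, equal to $c$ at $0$ and to $\emptyset$ at $1$.
\end{proof}

\appendix

\section{Additivity, stabilisation and two examples}\label{s:app}

\begin{proof}[Proof of Lemma~\ref{l:add}]
(1) For pairs $\BB,\BB'$, consider the restriction map and the sum
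\[Fr_m(Y,\BB\sqcup\BB')\to Fr_m(Y,\BB)\times Fr_m(Y,\BB')\xrightarrow{\oplus_m}Fr_{m+1}(Y,\BB\sqcup\BB').\]
Their composites in both orders are naively homotopic to $\sigma$: translate the part over $\BB'$ to $t=\lambda$, with $\lambda\in\A^1$. So restriction becomes an equivalence after applying $C_*$ and taking the union over $m$, and $\oplus_m$ provides its inverse.

(2) Filter the $\Gamma$-set by the number $l$ of connected components of the support. The $l$-th quotient is a wedge of copies of $\Lambda\mapsto\Lambda^{\wedge l}$. For $l\geq2$ its value on $S^n$ is $(2n-1)$-connected, so its spectrum is zero. The term $l=1$ gives the asserted wedge.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:kappa}]
Put $A_{m,n}=\Sigma_{\PP^1}^{-n}\Sigma^\infty_{\PP^1}Fr_m(-,\BB\wedge\TT^n)$. In $SH(k)$, the morphism $\varkappa$ is
\[\colim_nA_{0,n}\to\colim_{m,n}A_{m,n}.\]
For any pair $\BB'$, a correspondence of level $m$ from $Y$ to $\BB'$ can be read as one of level $0$ from $Y\times(\PP^1)^m$ to $\BB'\wedge\TT^m$, with support in $Y\times\A^m$. This is the evaluation map
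\[ev\colon Fr_m(-,\BB')\wedge(\PP^1,\infty)^{\wedge m}\to B'\wedge T^m\]
of Voevodsky's lemma. It gives morphisms $A_{m,n}\to A_{0,n+m}$ whose composites with $A_{0,n}\to A_{m,n}$ are the transition maps. We claim that for even $m$ their composites with $A_{0,n+m}\to A_{m,n+m}$ are also the transition maps. Then $\varkappa$ is bijective on morphisms from compact objects, so it is an isomorphism.

Choose $\gamma\in SL_{2m}(k[\lambda])$ with $\gamma(0)=1$ and with $\gamma(1)$ the swap of the two blocks of size $m$. For $c\in Fr_m(Y,\BB')$, apply $\gamma(\lambda)$ to both the coordinates and the framing of $\sigma^mc$. Read the last $m$ coordinates as coordinates on $(\PP^1)^m$, and the last $m$ framing functions as a map to $\TT^m$. The support is finite over $Y\times\A^1$, so this defines a naive homotopy of morphisms
\[Fr_m(-,\BB')\wedge(\PP^1,\infty)^{\wedge m}\to Fr_m(-,\BB'\wedge\TT^m).\]
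At $\lambda=0$ it is the structure map, and at $\lambda=1$ it is $\sigma^m\circ ev$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:sharp}]
Let $Q$ be the complement of the diagonal in $\PP^1\times\PP^1$. It is affine, and the projection $Q\to\PP^1$ is a motivic equivalence. Let $\cc L$ be the pullback of $\cc O(1)$ to $Q$.

(1) Take $\BB=Q\wedge\TT$, and let $\zeta\in\tilde H^{4,2}(B,\mathbb Z)$ be the $T$-suspension of $c_1(\cc L)$. In $SH(k)$ there is a morphism
\[(\PP^1\times\PP^1)_+\to\PP^1_+\wedge T\cong B.\]
It pulls $\zeta$ back to the class of a rational point, up to sign, and this class is nonzero.

The support of any $c\in Fr(\PP^1\times\PP^1,\BB)$ is proper over $k$, so its image in $Q$ is finite. Hence $c$ comes from a correspondence to $Q'\wedge\TT$, where $Q'\subset Q$ is an open subscheme on which $\cc L$ is trivial. By naturality, the morphism defined by $c$ pulls $\zeta$ back to zero. So the canonical map is not surjective on $\pi_0$, even after group completion.

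(2) Every correspondence to $\A^1$ is homotopic to one with values in $\{1\}\subset\Gm$. So $C_*Fr(Q,\A^1//\Gm)$ is connected. But $\A^1//\Gm$ represents $T$ in $SH(k)$, and the morphism $Q_+\to(\PP^1,\infty)\to T$ is nonzero, being detected by $c_1(\cc L)$.
\end{proof}

Together with Theorem~\ref{t:main}, the second example also shows that the cofibre in Theorem~\ref{t:cone} can be nonzero.

\end{document}
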